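# Porosity of Julia sets under the large derivatives condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that the derivatives of the iterates of a rational map tend to infinity, at any rate, along the critical orbits in the Julia set. We prove that the Julia set is then either the sphere, or has upper Minkowski dimension less than 2 and is mean porous outside a set of Hausdorff dimension zero. Parabolic points are allowed, and the exceptional set cannot be omitted. The main step is to show that every such map is backward contracting.

## 1. Introduction

Throughout, $f$ is a rational map of degree $d\ge2$, $J$ is its Julia set, and $\mathcal C$ is the set of critical points in $J$. A critical value in $J$ is *exposed* if neither it nor any of its iterates is critical. Let $\mathcal V$ be the set of exposed critical values. The map has *large derivatives* if
$$|(f^n)'(v)|\to\infty\quad\text{for every }v\in\mathcal V.\tag{LD}$$
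Only the times of close approach to $\mathcal C$ will matter. Using the spherical metric, and with $\inf\emptyset=\infty$, set
$$\Lambda(f)=\lim_{\varepsilon\to0}\ \inf\{|(f^{n+1})'(v)|:\ v\in\mathcal V,\ n\ge0,\ \operatorname{dist}(f^n(v),\mathcal C)<\varepsilon\}.$$
The Collet-Eckmann condition asks for exponential growth in (LD), and (LD) implies $\Lambda(f)=\infty$.

For $x\in J$, let $p_k(x)2^{-k}$ be the radius of the largest disc in $B(x,2^{-k})\setminus J$. Put
$$E_n(p,\beta)=\big\{x\in J:\ \#\{0\le k<n: p_k(x)\ge p\}<\beta n\big\}.$$
The set $J$ is *mean porous* if, for some $p,\beta>0$, all these sets are empty. It is *mean porous at $x$* if, for some $p,\beta>0$, only finitely many of them contain $x$.

**Theorem 1.1.** *For $d\ge2$ and $t>0$ there is $K(d,t)<\infty$ with the following property. If $\Lambda(f)>K(d,t)$ and $J\ne\hat{\mathbb C}$, then there are $p,\beta,C>0$ such that, for every $n$, the set $E_n(p,\beta)$ can be covered by $C2^{tn}$ discs of radius $2^{-n}$.*

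*In particular, if (LD) holds and $J\neq\hat{\mathbb C}$, then $J$ is mean porous at all points outside a set of Hausdorff dimension zero.*

Counting boxes then gives

**Corollary 1.2.** *If $\Lambda(f)>K(d,1)$, and in particular if (LD) holds, then either $J=\hat{\mathbb C}$ or the upper Minkowski dimension of $J$ is less than 2.*

Both results rest on an estimate for *pullbacks*, that is, components of preimages under $f^n$, where $n\ge0$ is called the *order*. For $c\in\mathcal C$ let $m_c\ge1$ be least such that $v_c=f^{m_c}(c)$ is exposed. Let $V_c(\delta)$ be the component of $f^{-m_c}(\overline B(v_c,\delta))$ containing $c$. Following [R], call $f$ *backward contracting with constant $r$* if, for all small $\delta$, every pullback of any $V_c(r\delta)$ that comes within distance $\delta$ of $\mathcal V$ has diameter less than $\delta$.

**Theorem 1.3.** *For $d\ge2$ and $r>1$ there is $K<\infty$ such that every rational map of degree $d$ with $\Lambda(f)>K$ is backward contracting with constant $r$.*

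Przytycki and Rohde [PR] proved mean porosity for Collet-Eckmann maps without parabolic points and with $J\ne\hat{\mathbb C}$. They deduced that the Minkowski dimension is less than 2; see also [KR]. Przytycki and Urbański [PU] extended this to parabolic and topological versions of the Collet-Eckmann condition. Graczyk and Smirnov [GS] obtained the dimension bound when $\sum_n|(f^n)'(v)|^{-\alpha}<\infty$ for a sufficiently small $\alpha$. Some hypothesis is necessary, by Shishikura's theorem [S].

Rivera-Letelier [R] introduced backward contraction and derived it from summability with $\alpha=1$. It was derived from (LD) for interval maps in [BRSS]. Li and Shen [LS2] did the same for at most finitely renormalizable polynomials without indifferent cycles.

The closest predecessor of Corollary 1.2 is the work of Rivera-Letelier and Shen [RS]; see also [LS1]. In the absence of indifferent cycles, it gives dimension less than 2 for these polynomials and for rational maps that are summable with $\alpha=1$. The same two alternatives are still the hypotheses of the recent paper [J]. Our results need no summability, no restriction to polynomials, and no assumption on renormalization or periodic points. Theorem 1.3 also supplies the backward contraction assumed in the other results of [R] and [RS].

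Summability enters the earlier proofs through the shrinking neighborhoods of Przytycki [Pr], where a round disc is shrunk to avoid each critical value that is met. We instead cut a small piece out of the domain. A critical value at depth $\varepsilon$ then costs only $\varepsilon^2$ in conformal radius. This cost is bounded by a product of two lengths, one in the domain and one in its pullback. Both are square summable for reasons of area, so no growth rate is needed. This is done in Section 2.

In Section 3 we pull back holes, as in [PR], and count the points where this fails in most scales. The count is related to the vanishing of the badness exponent in [RS].

Section 4 shows that the exceptional set in Theorem 1.1 is unavoidable. It also strengthens the conclusion of [PR], under the hypotheses of that paper, to $\sum_{k<n}1/p_k(x)\le Cn$ for all $x\in J$. Corollary 1.2 is proved in Section 5. We do not determine the best values of the constants $K$.

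## 2. Proof of Theorem 1.3

We use the Koebe theorems [P] and the basic theory of iteration [Mi] freely.

Call a point *remote* if its forward orbit stays at positive distance from $\mathcal C$. Repelling periodic points are remote. So are all Fatou points, since by Sullivan's theorem and the classification of Fatou components their orbits accumulate on $J$ only at parabolic cycles.

After a rotation we may assume that $\infty$ is remote, that $\infty\notin J$ if $J\neq\hat{\mathbb C}$, and that the critical values are bounded in terms of $d$. Pullbacks of small neighborhoods of $\mathcal C$ then omit $\infty$. From now on we use the **Euclidean** metric. In Theorem 1.3 this changes $r$ by a factor depending only on $d$. In Theorem 1.1 it affects only $p,\beta,C$.

Write
$$F_c(z)=f^{m_c}(z)=v_c+a_c(z-c)^{\ell_c}+\cdots,\qquad R_c(\delta)=(\delta/|a_c|)^{1/\ell_c}.$$
As $f$ has $2d-2$ critical points, $2\le\ell_c\le q:=4^{d-1}$. Fix a small $\delta_0$. Let $\lambda(z)=|F_c(z)-v_c|$ on $V_c(\delta_0)$, and let $\lambda=\delta_0$ outside these sets. For $\delta<\delta_0$ put
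$$V(\delta)=\bigcup_cV_c(\delta)=\{\lambda\le\delta\}.$$
Then
$$B(c,R_c(\delta)/2)\subset V_c(\delta)\subset B(c,2R_c(\delta)),\tag{2.1}$$
and, with ratios tending to 1 as $z\to c$,
$$|F_c'(z)|\sim\ell_c|a_c||z-c|^{\ell_c-1}\sim\ell_c\lambda(z)/R_c(\lambda(z)).\tag{2.2}$$

Suppose that $\Lambda(f)>K$, that $T\ge1$ is fixed and that $\delta$ is small. For $v\in\mathcal V$ we have
$$f^j(v)\in B(c,TR_c(\delta))\ \Longrightarrow\ |(f^j)'(v)|\ge\frac{K}{C(d,T)}\,\frac{R_c(\delta)}\delta.\tag{2.3}$$
Indeed, $f^{j+m_c-1}(v)$ is close to the critical point $f^{m_c-1}(c)$. Hence $|(f^{j+m_c})'(v)|\ge K/C(d)$, and (2.2) applies.

**Proposition 2.1.** *For $d\ge2$ and $A\ge100$ there is $K$ such that the following holds if $\Lambda(f)>K$ and $\delta$ is small. Suppose that the orbit of $x$ first enters $V(\delta)$ at time $n\ge0$, at the point $y=f^n(x)\in V_c(\delta)$. Put $\rho=R_c(\delta)$. Then:*

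*(i) there is a branch $\phi$ of $f^{-n}$ on $B(y,A\rho)$ with $\phi(y)=x$;*

*(ii) if $\operatorname{dist}(x,\mathcal V)\le\delta$, then $|(f^n)'(x)|\ge A\rho/\delta$.*

*Proof.* Constants $C$ in this proof depend only on $d$ and $A$. Let $z_j=f^{n-j}(x)$, so that $z_j\notin V(\delta)$ for $1\le j\le n$. We construct simply connected domains
$$B(y,8A\rho)=U_0\supset U_1\supset\dots\supset U_n\ni y$$
and branches $\phi_j$ of $f^{-j}$ on $U_j$ with $\phi_j(y)=z_j$, such that the conformal radii at $y$ satisfy
$$\operatorname{rad}U_j\ge4A\rho.\tag{2.4}$$
By the one-quarter theorem $U_j\supset B(y,A\rho)$, so this proves (i).

Assume the construction is done up to some $j<n$. Let $\psi:\mathbb D\to U_j$ be conformal with $\psi(0)=y$, and let $h=\phi_j\circ\psi$. The map $h$ is univalent.

*Step 1: obstacles.* The point $z_{j+1}$ is not critical: it is not in $\mathcal C$, and for small $\delta$ the orbits of the other critical points miss $U_0$. Continue the germ of $f^{-1}\circ h$ with value $z_{j+1}$ at $0$ along the radii of $\mathbb D$. The continuation can stop at $w$ only if the lift of $h([0,w])$ ends at a critical point $c'$. Call such a $w$ an *obstacle*, and call $v=h(w)=f(c')$ its *value*. Each critical value belongs to at most one obstacle.

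Since $f^{j+1}(c')\in U_0$, we have $c'\in\mathcal C$. We claim that $v$ is exposed. If not, then $j+1<m_{c'}$, because $(f^j)'(v)\ne0$. This leaves finitely many possibilities for $f^{j+1}(c')$. For small $\delta$ it follows that $f^{j+1}(c')=c$ and $F_{c'}=F_c\circ f^{j+1}$. The lifted path then lies in $V_{c'}(\delta_0)$, and $\lambda(z_{j+1})=\lambda(y)\le\delta$, a contradiction.

Thus $m_{c'}=1$. As $z_{j+1}\notin V_{c'}(\delta)$, the path $h([0,w])$ is not contained in $\overline B(v,\delta)$. Its length $L$ therefore satisfies $L\ge\max(\delta,|z_j-v|)$.

*Step 2: obstacles lie near the unit circle.* For an obstacle $w$ put
$$\varepsilon=1-|w|,\quad b=\varepsilon|\psi'(w)|,\quad\sigma=\operatorname{dist}(z_j,\partial h(\mathbb D)),\quad\tau=\operatorname{dist}(v,\partial h(\mathbb D)).$$
The set $\psi(B(w,\varepsilon))\subset U_0$ contains a disc of radius $b/4$, so $b\le C\rho$. By the Schwarz lemma and (2.3),
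$$\tau\le(1-|w|^2)|h'(w)|\le\frac{2b}{|(f^j)'(v)|}\le\frac CK\,\frac b\rho\,\delta.$$
For large $K$ this gives $\tau\le\delta$ and $\sigma\le L+\tau\le2L$. Hence
$$\delta+|z_j-v|+\sigma\le4L.\tag{2.5}$$

At arclength $s$ along $h([0,w])$, the distance to $\partial h(\mathbb D)$ is at most $\min(\sigma+s,\tau+L-s)$. The one-quarter theorem therefore gives
$$\log\frac{1+|w|}{1-|w|}\ge\frac12\int_0^L\frac{ds}{\min(\sigma+s,\tau+L-s)}\ge\frac12\log\frac{L^2}{4\sigma\tau}.$$
Consequently
$$\varepsilon^2\le\frac{16\sigma\tau}{L^2}\le\frac CK\cdot\frac b\rho\cdot\frac{\delta\sigma}{L^2}.\tag{2.6}$$
In particular $\varepsilon\le1/4$ for large $K$.

*Step 3: removing the obstacles.* For each obstacle remove the disc $\Delta_w=\overline B(w/|w|,2\varepsilon_w)$ from $\mathbb D$. Let $G$ be the component of the remainder that contains $0$. It is simply connected and misses the segments $[w,w/|w|]$. So $\phi_{j+1}$ exists on $U_{j+1}=\psi(G)$.

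Let $\chi:G\to\mathbb D$ be conformal with $\chi(0)=0$. The harmonic function $\log|\chi(\zeta)/\zeta|$ has boundary values $\log(1/|\zeta|)$. On $\partial G$ we have $|\zeta|\ge1/2$, so $\log(1/|\zeta|)\le1-|\zeta|^2$. The maximum principle yields
$$\log\Big|\frac{\chi(\zeta)}\zeta\Big|\le\sum_w4\varepsilon_w^2\,\frac{1-|\zeta|^2}{\big|\zeta-w/|w|\big|^2}.$$
At $\zeta=0$ this says
$$\log\frac{\operatorname{rad}U_j}{\operatorname{rad}U_{j+1}}\le4\sum_w\varepsilon_w^2.\tag{2.7}$$

*Step 4: two area estimates.* Fix $v$. Consider the stages $i\le j$ having an obstacle of value $v$, with associated numbers $\varepsilon_i,b_i,\sigma_i,L_i$. The set $U_i\setminus U_{i+1}$ contains a disc of radius $b_i/4$. These sets are disjoint, so
$$\sum b_i^2\le C\rho^2.\tag{2.8}$$

Next let $B'=B(c,\rho/4)\subset B(y,3\rho)$. For every $1\le i\le j$, the map $\phi_i$ is univalent on $B(y,A\rho)$ and omits the critical point $c$. Since $A\ge100$, the Koebe theorems give $\phi_i(B')\subset B(z_i,|z_i-c|/2)$. As $|z_i-c|\ge\rho/2$, we get $\phi_i(B')\cap B'=\emptyset$. From $f^i\circ\phi_k=\phi_{k-i}$ it follows that $\phi_0(B'),\dots,\phi_j(B')$ are pairwise disjoint.

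By Koebe again, $\phi_i(B')$ has area at least $\sigma_i^2/C$ and lies in $B(z_i,C\sigma_i)$. So by (2.5) we have $\delta+|z-v|\le CL_i$ on this set. Therefore
$$\sum\frac{\sigma_i^2}{L_i^4}\le C\int_{\mathbb C}\frac{d\operatorname{Area}(z)}{(\delta+|z-v|)^4}\le\frac C{\delta^2}.\tag{2.9}$$

By (2.6), (2.8), (2.9) and the Cauchy-Schwarz inequality, $\sum\varepsilon_i^2\le C/K$. Summing over $v$ and using (2.7), we obtain
$$\log\frac{\operatorname{rad}U_0}{\operatorname{rad}U_{j+1}}\le\frac CK\le\log2$$
for large $K$. This is (2.4) for $j+1$, and (i) is proved.

For (ii), apply (i) with $10A$ in place of $A$. If $|\phi'(y)|>\delta/(A\rho)$, then $\phi(B(y,5A\rho))$ contains $B(x,5\delta/4)$, and hence some $v\in\mathcal V$. Bounded distortion and (2.3) give
$$|\phi'(y)|\le\frac C{|(f^n)'(v)|}\le\frac{C\delta}{K\rho},$$
a contradiction for large $K$. $\square$

The passage from such a statement to backward contraction is due to Rivera-Letelier [R, Section 6]. We include the short argument.

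*Proof of Theorem 1.3.* Take $A\ge\max(100,13r)$ and $\delta$ small. We prove two assertions about a pullback $W$ of $V_c(\delta)$, by induction on its order $m$:

(a) if $W$ meets $V_{c'}(\delta)$, then $W\subset V_{c'}(2\delta)$;

(b) if $\operatorname{dist}(W,\mathcal V)\le\delta$, then $\operatorname{diam}W<\delta/r$.

Assertion (b), with $r\delta$ in place of $\delta$, implies the theorem.

If $m\ge m_{c'}$, then (a) follows from (b) for $F_{c'}(W)$. If $m<m_{c'}$, then for small $\delta$ we must have $f^m(c')=c$, and so $W\subset V_{c'}(\delta)$.

Now take any $x\in W$. Its orbit first enters $V(\delta)$ at a time $n\le m$, at some $y\in V_{c'}(\delta)$. Put $\rho=R_{c'}(\delta)$. By (a) and (2.1), $f^n(W)\subset B(y,5\rho)$. With $\phi$ as in Proposition 2.1, the growth theorem gives
$$\operatorname{diam}W\le12\rho|\phi'(y)|.\tag{2.10}$$
Choosing $x$ within $\delta$ of $\mathcal V$ and using Proposition 2.1(ii), we obtain (b). $\square$

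## 3. Proof of Theorem 1.1

Now $J$ is a nowhere dense compact subset of $\mathbb C$. We use a large $M=2^\mu$, $\mu\in\mathbb N$, and then a large $A\ge\max(100,M^q)$. Both depend only on $d$ and $t$, and the requirements on them appear below. Let $K(d,t)$ be large enough for Proposition 2.1 with this $A$, and for assertion (b) above with $r=2$.

Let $\pi(z)$ be the minimum of 1 and the distance from $z$ to the parabolic periodic points. We need two facts.

(F1) *For each $\eta>0$ there is $\kappa>0$ such that all pullbacks of the discs $B(y,\kappa\pi(y))$, $y\in J$, lie in the $\eta$-neighborhood of $J$.*

(F2) *For each $\kappa>0$ there is $\kappa'>0$ such that every disc $B(z,s)$ with $s\ge\kappa\pi(z)$ contains a disc of radius $\kappa's$ disjoint from $J$.*

Both follow from the flower theorem, by which $J$ is confined, near a parabolic point, to arbitrarily thin sectors about the repelling directions. For (F1), the forward orbit of a compact subset of the Fatou set approaches $J$ only at parabolic points and along attracting directions. So $\operatorname{dist}(\cdot,J)/\pi$ is bounded below on this orbit. In (F2), the thin sectors handle small $s$, and the remaining $s$ are handled because $J$ is compact and nowhere dense.

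Let $\omega(\delta)$ be the supremum of the diameters of the pullbacks of the sets $V_c(\delta)$. By (2.10) and the one-quarter theorem, for each such pullback $W$ some pullback of a disc $B(c',2AR_{c'}(\delta))$ contains a disc of radius $\operatorname{diam}W$. Thus (F1) implies that $\omega(\delta)\to0$ as $\delta\to0$.

The next proof follows Mañé [M], with backward contraction in place of non-recurrence.

**Lemma 3.1.** *For each $\varepsilon>0$ there is $\kappa>0$ such that all pullbacks of the discs $B(y,\kappa\pi(y)/4)$, $y\in J$, have diameter at most $\varepsilon$.*

*Proof.* Let $\rho=\kappa\pi(y)$. Call the discs $B(z,(\rho-|z-y|)/4)$, $z\in B(y,\rho)$, *admissible*. The double $2D$ of an admissible disc $D$ is covered by $N_0$ admissible discs, where $N_0$ is an absolute constant.

Let $\varepsilon_0>0$ be smaller than all distances between distinct critical values. Fix a small $\delta_2$ with $\omega(\delta_2)\le\varepsilon_0$. We may assume that $N_0d\varepsilon\le\varepsilon_0$ and that $\overline B(c,N_0d\varepsilon)\subset V_c(\delta_2)$ for all $c\in\mathcal C$. Choose $k$ with $\omega(2^{-k}\delta_2)\le\varepsilon$. By (F1) we may take $\kappa<\varepsilon$ so small that pullbacks of $B(y,\rho)$ contain neither $\infty$ nor critical points outside $J$.

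Suppose that some admissible $D$ has a pullback $W'$ with $\operatorname{diam}W'>\varepsilon$, and choose these with least order $n$. Let $W_0=2D,W_1,\dots,W_n\supset W'$ be the corresponding pullbacks of $2D$. Call $j\ge1$ *critical* if $W_j$ contains a critical point.

If $j<n$ and no index before $j$ is critical, then $f^j$ has degree at most $d$ on $W_j$. So $W_j$ is covered by $N_0d$ pullbacks of order $j$ of admissible discs, and $\operatorname{diam}W_j\le N_0d\varepsilon$. If such a $j$ is itself critical, then $W_j\subset V(\delta_2)$, and all later $W_i$ have diameter at most $\varepsilon_0$. Hence each $W_j$ with $j<n$ contains at most one critical value. By induction, $W_n$ is simply connected.

Let $m\ge1$ be an upper bound for the numbers $m_c$. Suppose that $W_i\subset V(\delta)$, where $\delta\le\delta_2$, and that $c\in W_j$ with $j\ge i+m$. Assertion (b) shows that $W_{j-m_c}\subset B(v_c,\delta/2)$, so $W_j\subset V(\delta/2)$. There are therefore at most $km$ critical indices. Otherwise some $W_j$ would lie in $V(2^{-k}\delta_2)$, giving $\operatorname{diam}W_n\le\varepsilon$.

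Thus $f^n:W_n\to2D$ is a proper map of simply connected plane domains, of degree at most $d^{km}$. For such a map, $W_n$ contains a disc of radius $\operatorname{diam}W'/C$, where $C$ depends only on the degree bound [PR, Lemma 2.1]. The number $\varepsilon/C$ is independent of $\kappa$ and $y$. For small $\kappa$ this contradicts (F1). $\square$

Fix a small $\delta_1<1$ such that Proposition 2.1 holds for $\delta\le\delta_1$. We also require that pullbacks of the discs $B(c,2AR_c(\delta_1))$ contain no parabolic periodic point and no disc of radius 1.

Write $D_n(x)=|(f^n)'(x)|$. If the orbit of $x\in J$ first enters $V(\delta_1)$ at time $n$, in $V_c(\delta_1)$, then Proposition 2.1(i) and the one-quarter theorem give
$$R_c(\delta_1)/D_n(x)\le\pi(x).\tag{3.1}$$

Let $r_n(x)$ be the largest $r$ such that $f,\dots,f^n$ are finite and injective on $B(x,r)$, with $r_0=\infty$. For $x\in J$ it decreases to zero. We have
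$$\frac1{r_{n+k}(x)}\le\frac2{r_n(x)}+\frac{D_n(x)}{r_k(f^n(x))}.\tag{3.2}$$
Indeed, denote the right side by $1/u$. By the growth theorem, $f^n$ maps $B(x,u)$ into the disc about $f^n(x)$ of radius $D_n(x)u/(1-2u/r_n(x))=r_k(f^n(x))$.

We apply (3.2) to three kinds of orbit segments. If the orbit of $x$ first enters $V(\delta)$, $\delta\le\delta_1$, at time $n$ and in $V_c(\delta)$, then Proposition 2.1(i) gives
$$1/r_n(x)\le D_n(x)/R_c(\delta).\tag{3.3}$$
If $x\in V_c(\delta_1)$, the local form of $F_c$ gives, with $C_0=4q$,
$$1/r_{m_c}(x)\le C_0/|x-c|.\tag{3.4}$$
If $x,\dots,f^n(x)\in J\setminus V(\delta_1)$, then
$$1/r_{n+1}(x)\le C_fD_n(x)/\pi(f^n(x)),\tag{3.5}$$
where $C_f\ge1$ depends on $f$ and $\delta_1$. To see this, apply Lemma 3.1 with $\varepsilon$ less than the distance from $J\setminus V(\delta_1)$ to the critical points. This bounds $1/r_n(x)$. Then use (3.2) and the fact that $r_1$ is bounded below on $J\setminus V(\delta_1)$.

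It will suffice to consider the set $\mathcal R$ of repelling periodic points, which is dense in $J$. For $y\in\mathcal R$ and $s>0$ define
$$\varphi(y,s)=\begin{cases}\dfrac{\delta_1}A\min\big(1,s/\pi(y)\big)^q,&y\notin V(\delta_1),\\[2mm]\max\limits_{\lambda(y)\le\delta\le\delta_1}\delta\min\big(1,s/R_c(\delta)\big)^q,&y\in V_c(\delta_1).\end{cases}$$
For $x\in\mathcal R$ put
$$\Phi(x,r)=\max\{\varphi(f^n(x),rD_n(x)):\ n\ge0,\ r_n(x)\ge r\}.$$
This measures how large $B(x,r)$ becomes under univalent iteration. From the definition,
$$\Phi\le1,\qquad\Phi(x,1)\ge\delta_1/A,\qquad\Phi(x,r/M)\ge M^{-q}\Phi(x,r).\tag{3.6}$$

**Lemma 3.2.** *Put $C_1=(24C_0)^q$ and $\varphi_1=(\delta_1/A)(4C_f)^{-q}$. Let $y\in\mathcal R$, $s>0$, $0<\gamma\le1$ and $0<\delta\le\delta_1$. Assume that*
$$sD_n(y)\,\delta'/R_c(\delta')\ge\gamma\delta\tag{3.7}$$
*whenever $\delta\le\delta'\le\delta_1$ and the orbit of $y$ first enters $V(\delta')$ at time $n$, in $V_c(\delta')$. Then*
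$$\Phi(y,s)\ge\min(\varphi_1,\gamma^q\delta/C_1).$$

*Proof.* Write $y_j=f^j(y)$ and $D_j=D_j(y)$. Let $N$ be largest with $r_N(y)\ge s$. If the orbit enters $V(\delta)$ by time $N$, then (3.7) with $\delta'=\delta$ gives $\Phi(y,s)\ge\gamma^q\delta$. Assume that it does not.

Set $t_0=0$. Suppose that $t_{i-1}\le N$ and that
$$\lambda_i=\min\{\lambda(y_j):t_{i-1}\le j\le N\}$$
is at most $\delta_1$. Let $j_i$ be the first time this minimum is attained, say with $y_{j_i}\in V_{c_i}(\lambda_i)$. Put
$$t_i=j_i+m_{c_i},\qquad\theta_i=sD_{j_i}/R_{c_i}(\lambda_i).$$
Continue as long as possible. Then $\delta<\lambda_1\le\lambda_2\le\cdots$.

The times $j_i$ and $t_i$ cut $[0,N+1]$ into segments of the kinds (3.3) and (3.4). Either the last segment of kind (3.4) reaches $N+1$, where we truncate it, or there is a final segment of kind (3.5). Use (3.2) repeatedly, always splitting off the first segment, so that each term acquires the factor 2 at most once. We obtain
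$$1<\frac s{r_{N+1}(y)}\le6C_0\sum_i\theta_i+2C_f\frac{sD_N}{\pi(y_N)},$$
where the last term occurs only if $y_N\notin V(\delta_1)$.

If that term occurs and is at least $1/2$, then $\Phi(y,s)\ge\varphi_1$. Otherwise there is $k$ with $\theta_k\ge2^{-k}/(12C_0)$.

By (3.7), $\theta_1\lambda_1\ge\gamma\delta$. Since $|y_{t_i}-v_{c_i}|=\lambda_i\le\lambda_{i+1}$, Proposition 2.1(ii) and (2.2) give
$$\theta_{i+1}\lambda_{i+1}\ge AsD_{t_i}\ge A\theta_i\lambda_i.$$
Now $\Phi(y,s)\ge\lambda_k\min(1,\theta_k)^q$. If $\theta_k\ge1$, this exceeds $\delta$. If not, it is at least
$$A^{k-1}\gamma\delta\,\big(2^{-k}/(12C_0)\big)^{q-1}\ge\gamma\delta/C_1,$$
because $A\ge2^q$. $\square$

Let $Z_r$ be the set of $z$ such that $f^n(z)\in\mathcal C$ and $r_n(z)\ge r/2$ for some $n\ge0$. Two points of $Z_r$ at distance less than $r/2$ have the same $n$. Otherwise the higher iterate would have a critical point in a disc where it is injective. It follows that
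$$\text{a set of diameter less than }r/2\text{ contains at most }2d-2\text{ points of }Z_r.\tag{3.8}$$

**Lemma 3.3.** *Let $M\ge48C_0$ and $\varphi_0=\min(\varphi_1/A,\delta_1/A^q)$. For $x\in\mathcal R$ and $r>0$, at least one of the following holds:*

(H) $\ \Phi(x,r)\ge\varphi_0$;

(P) $\ \operatorname{dist}(x,Z_r)\le24C_0r/M$;

(I) $\ \Phi(x,r/M)\ge\dfrac A{3^qC_1}M^{-q}\,\Phi(x,r)$.

*Proof.* Assume that (H) and (P) fail. Write $\Phi=\Phi(x,r)=\varphi(y,s)$, where $y=f^n(x)$, $s=rD_n(x)$ and $r_n(x)\ge r$. Let $m=0$ if $y\notin V(\delta_1)$, and let $m=m_c$ if $y\in V_c(\delta_1)$. Put
$$y'=f^m(y),\qquad s'=3sD_m(y)/M,\qquad a=AM^{-q}\ge1.$$
We claim that $(y',s')$ satisfies (3.7) for some $\gamma,\delta$ with $\gamma^q\delta\ge a\Phi$.

If $y\notin V(\delta_1)$, then $s<\pi(y)$, since $\Phi<\delta_1/A$. By (3.1) we can take $\delta=\delta_1$ and $\gamma=s/(M\pi(y))$.

If $y\in V_c(\delta_1)$, then $s<R_c(\delta_1)$, since $\Phi<\delta_1$. As $q\ge\ell_c$, the maximum defining $\varphi(y,s)$ is attained at $\delta_*=\max(\lambda(y),|a_c|s^{\ell_c})$. So $\Phi=\delta_*\theta^q$ with $\theta=s/R_c(\delta_*)\le1$. Moreover
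$$|y-c|\ge6C_0s/M.\tag{3.9}$$
Otherwise $f^n(B(x,24C_0r/M))$ would contain $c$ by the one-quarter theorem, and (P) would hold.

For either value of $\delta_*$ we thus have $|y-c|\ge R_c(\delta_*)/M$. By (2.2), $s'\ge M^{-q}\theta\delta_*$. Since $|y'-v_c|\le\delta_*$, Proposition 2.1(ii) shows that the left side of (3.7) for $(y',s')$ is at least $As'\ge a\theta\delta_*$ whenever $\delta_*\le\delta'\le\delta_1$. Take
$$\gamma=\min(1,a\theta),\qquad\delta=\max(1,a\theta)\,\delta_*.$$
Then $\delta\le\delta_1$, because $\delta\le a^q\Phi$ when $a\theta>1$. Also $\gamma^q\delta=\gamma^{q-1}a\theta\delta_*\ge a\Phi$. This proves the claim.

Lemma 3.2 now gives $\Phi(y',s')\ge a\Phi/C_1$. Let the maximum defining $\Phi(y',s')$ be attained at time $k$. By (3.2), together with (3.4) and (3.9) when $m>0$,
$$\frac1{r_{n+m+k}(x)}\le\frac2r+\frac{2D_n(x)}{r_m(y)}+\frac{D_{n+m}(x)}{s'}\le\frac2r+\frac M{3r}+\frac M{3r}\le\frac Mr.$$
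As $(r/M)D_{n+m}(x)=s'/3$, it follows that $\Phi(x,r/M)\ge3^{-q}\Phi(y',s')$. This gives (I). $\square$

*Proof of Theorem 1.1.* We first check that (H) produces holes. If it holds, there is $n$ with $r_n(x)\ge r$ and $rD_n(x)\ge\kappa\pi(f^n(x))$, where $\kappa>0$ is independent of $x$ and $r$. By (F2) and the bounded distortion of $f^n$ on $B(x,r/2)$, there is $p>0$, also independent of $x$ and $r$, such that
$$\text{each disc of radius }r/8\text{ in }B(x,r/2)\text{ contains a disc of radius }pr\text{ disjoint from }J.\tag{3.10}$$

For $x\in\mathcal R$ and $k\ge0$, label $k$ by the first of H, P, I that holds for $r=M^{-k}$. Let $\alpha=t/8$, and require that $(A/(3^qC_1))^\alpha\ge M^q$. If $e$ of the first $n$ labels are I, then (3.6) gives
$$1\ge\Phi(x,M^{-n})\ge\frac{\delta_1}A\,M^{-qn}\Big(\frac A{3^qC_1}\Big)^e.$$
Hence $e\le\alpha n+C$. From here on $C$ may depend on $f$, $M$ and $A$, but not on $x$ or $n$.

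Call the half-open squares of the standard grid of side $M^{-k}$ *squares of generation $k$*. Each contains $M^2$ squares of generation $k+1$. By (3.8), those of its points for which $k$ has label P lie in at most $C_2$ of these subsquares, where $C_2$ depends **only on $d$**. Require that $3C_2\le M^{t/2}$.

Let $X_n$ be the set of $x\in\mathcal R$ with fewer than $\alpha n$ labels H among the first $n$. There are at most $3^n$ sequences of labels. So $X_n$ meets at most
$$C\,3^nC_2^nM^{4\alpha n}\le CM^{tn}\tag{3.11}$$
squares of generation $n$.

Given $x\in J$ and $n\ge1$, choose $x'\in\mathcal R$ with $|x-x'|<M^{-n}/2$. If $x'\notin X_n$, then (3.10) gives $p_{\mu k}(x)\ge p$ for at least $\alpha n$ values $k<n$. So for $\beta=\alpha/(2\mu)$ and $\mu n\le N<\mu(n+1)$, the set $E_N(p,\beta)$ lies in the $M^{-n}$-neighborhood of $X_n$. The covering estimate follows from (3.11).

Finally, a point where $J$ is not mean porous lies in infinitely many of the sets $E_N(p,\beta)$. Such points form a set of Hausdorff dimension at most $t$. If $\Lambda(f)=\infty$, this holds for every $t>0$. $\square$

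## 4. On porosity at every point

Under the hypotheses of [PR] no exceptional set is needed, and more than mean porosity is true.

**Proposition 4.1.** *Let $f$ be a Collet-Eckmann map without parabolic periodic points, and let $J\ne\hat{\mathbb C}$. Then there is $C$ such that*
$$\sum_{k=0}^{n-1}\frac1{p_k(x)}\le Cn\qquad\text{for all }x\in J,\ n\ge1.$$
*In particular, for every $p>0$, at most $Cpn$ of the first $n$ scales have $p_k(x)<p$.*

*Proof.* Fix a closed disc $H\subset\mathbb C\setminus J$. Let $\rho_j$ be the distance from $x$ to $\bigcup_{0\le i<j}f^{-i}(H)$, with $\rho_0=\infty$. Let $N_k$ be the least $j$ with $\rho_j<2^{-k}$.

By [PR, Proposition 3.1], there are $\eta>0$ and $\xi<1$ such that pullbacks of order $j$ of the discs $B(y,\eta)$, $y\in J$, have diameter at most $C\xi^j$. By Montel's theorem and compactness, each such disc meets $f^{-i}(H)$ for some bounded $i$. Hence $N_n\le Cn$ for $n\ge1$.

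Fix $k$. Between $j=N_k-1$ and $j=N_{k+1}$, the sequence $\min(\rho_j,2^{-k})$ drops by more than $2^{-k-1}$. So in some step, from $j$ to $j+1$, it drops by
$$g\ge2^{-k-1}/(N_{k+1}-N_k+1).$$
Choose $z\in f^{-j}(H)$ with $|z-x|=\rho_{j+1}$. Then $B(z,g)\subset B(x,2^{-k})$, and if $j\ge1$ the map $f^{j-1}$ omits $H$ on $B(z,g)$. The spherical derivative of $f^j$ is therefore at most $C/g$ on $B(z,g/2)$. This is also true for $j=0$.

As $H$ has positive distance from $J$, a disc $B(z,g/C')$ misses $J$. Thus $1/p_k(x)\le C(N_{k+1}-N_k+1)$, and we sum over $k$. $\square$

Under (LD) alone, mean porosity can fail. A stronger hairiness statement for the following example was announced by Rivera-Letelier, as reported in [Pe]. We prove what we need.

**Proposition 4.2.** *The real quadratic Fibonacci polynomial $f$ satisfies (LD), but $J$ is not mean porous at the critical point $0$.*

*Proof.* For (LD) see [LM, Lemma 5.9]. Let $g_n=f^{u_n}$, where the $u_n$ are the Fibonacci numbers, so that $g_n=g_{n-2}\circ g_{n-1}$. We use the scaling results of [LM] and [L]; see also [W, Sections 2 and 3]. There are real numbers $\xi_n\ne0$ such that
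$$g_n(\xi_nz)/\xi_{n-1}\to z^2-1$$
uniformly in complex neighborhoods of $0$ and $\pm1$, and such that $T_n=|\xi_{n-1}/\xi_n|$ satisfies $n^{-1}\log_2T_n\to1/3$.

The even functions $g_n(\xi_{n-1}w)/\xi_{n-3}$ therefore converge to $w^4-2w^2$ near $0$. So $g_n(z)-g_n(0)$ is asymptotically a multiple of $z^2$ when $z/\xi_{n-1}\to0$. Evaluating at $z=\xi_n$ identifies the multiple. Since $g_n(0)\sim-\xi_{n-1}$, we get
$$g_n(z)=(1+o(1))\,\xi_{n-1}(z/\xi_n)^2\quad\text{as }z/\xi_n\to\infty,\ z/\xi_{n-1}\to0.\tag{4.1}$$

Write a small radius as $s=|\xi_n|T_n^\tau$ with $0\le\tau<1$, and call $\tau\in\mathbb R/\mathbb Z$ its *phase*. If radii $s_i\to0$ have phases tending to $\tau\ne0$, then (4.1) applies for $|z|\asymp s_i$. The moduli of the images tend to zero, and their phases tend to $2\tau$.

Fix $p>0$ and choose $m$ with $2^mp>4\pi$. Suppose that $B(0,s_i)\setminus J$ contains a disc $B(z_i,ps_i)$ for each $i$, and that $2^m\tau\ne0$ in $\mathbb R/\mathbb Z$. Applying (4.1) $m$ times gives iterates of $f$ of the form $(1+o(1))b_iz^{2^m}$ on $B(z_i,ps_i/2)$, with values tending to zero. For large $i$ the image of this disc contains a small circle about $0$. That circle lies in the Fatou set. This is impossible, since $J$ is connected and contains $0$.

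Hence, as $k\to\infty$, the phases of the radii $2^{-k}$ with $p_k(0)\ge p$ approach the finite set $2^{-m}\mathbb Z/\mathbb Z$. These radii make up only $o(n)$ of the $(1+o(1))n/3$ dyadic radii between $|\xi_n|$ and $|\xi_{n-1}|$. So the corresponding $k$ have density zero. $\square$

## 5. Dimension of the Julia set

The points with few holes are controlled by (3.11). For the others we use the mass distribution argument of Rams given in [PR, Section 4].

*Proof of Corollary 1.2.* Use the notation of Section 3 with $t=1$. Let $x\in\mathcal R$, and let $Q$ be its square of generation $k$. The set $Q\cap B(x,M^{-k}/2)$ contains a disc of radius $M^{-k}/8$. So by (3.10) there is a fixed $N$ with this property: if $k$ has label H for $x$, then at most $M^{2N}-1$ of the squares of generation $k+N$ in $Q$ meet $J$.

For each $b\in\{0,\dots,N-1\}$, give mass 1 to every square of generation $b$ that meets $J$. Pass the mass down $N$ generations at a time, dividing it equally among the subsquares that meet $J$. Stop at the generation $n_b\in[n,n+N)$ with $n_b\equiv b\pmod N$. The total mass is bounded independently of $n$.

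If $x\in\mathcal R\setminus X_n$, then for some $b$ at least $\alpha n/N$ of the integers $k<n$ with label H are congruent to $b$. The square of generation $n_b$ containing $x$ then has mass at least
$$M^{-2n_b}(1-M^{-2N})^{-\alpha n/N}.$$
Summing over $b$ and using (3.11), we see that $\mathcal R$ meets at most
$$CM^{2n}(1-M^{-2N})^{\alpha n/N}+CM^n$$
squares of generation $n$. The closures of these squares cover $J$, so its upper Minkowski dimension is less than 2. $\square$
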